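\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dr}{\,\frac{\mathrm{d}r}{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ioff}{\iint_{x\neq y}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dive}{div}
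\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Point vortices with rough Kraichnan noise]{Mean-field limit of point vortices with rough\\ Kraichnan noise and unbounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the stochastic 2D Euler equations with $L^p$ vorticity as the mean-field limit of point vortices on the torus, all advected by the same incompressible Kraichnan noise of spatial regularity $\alpha\in(0,1)$.
Earlier derivations of the Euler equations with transport noise required a Lipschitz noise and bounded vorticity.
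We reach every $p\ge 1/(1-\alpha)$, which is the full range of the uniqueness theorem of Bagnara and Galeati, critical exponent included.
The Biot--Savart kernel is not regularized, the circulations may have both signs, the initial positions may be deterministic, and the rate of convergence is algebraic.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns $N$ point vortices on $\T^2=\R^2/\Z^2$, with circulations $\gamma_i/N$ of arbitrary signs, immersed in a common random velocity field $W$:
\begin{equation}\label{eq:vortices}
 \dd X^i=\frac1N\sum_{j\neq i}\gamma_j K(X^i-X^j)\dd t+\circ\dd W(X^i),\qquad i=1,\dots,N.
\end{equation}
Here $K=-\nabla^\perp G$ is the Biot--Savart kernel and $G$ is the zero-mean solution of $-\Delta G=\delta_0-1$.
The field $W$ is the incompressible Kraichnan noise \cite{Kra} with parameter $\alpha\in(0,1)$, namely the centered Gaussian field with
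\begin{equation}\label{eq:cov}
 \E[W_t(x)\otimes W_{t'}(y)]=(t\wedge t')\,\sC(x-y),\qquad
 \sC(z)=\sum_{k\in\Z^2\setminus\{0\}}\frac{P_k^\perp}{|k|^{2+2\alpha}}\,e^{2\pi i k\cdot z},
\end{equation}
where $P_k^\perp$ is the projection orthogonal to $k$. In space, $W$ is H\"older continuous of any order below $\alpha$ and is not Lipschitz. We set $Q\coloneqq\sC(0)-\sC$.

The empirical vorticity $\mu^N_t\coloneqq\frac1N\sum_i\gamma_i\delta_{X^i_t}$ is formally a solution of the stochastic Euler equations
\begin{equation}\label{eq:euler}
 \dd\theta+u\cdot\nabla\theta\dd t+\circ\dd W\cdot\nabla\theta=0,\qquad u=K*\theta .
\end{equation}
The mean-field problem asks whether $\mu^N_t$ stays close to a given solution $\theta_t$ of \eqref{eq:euler} as $N\to\infty$, provided it does so at time zero.

Without noise, this is a classical question. For smooth vorticity, convergence was proved in \cite{GHL} for vortices starting on a grid and in \cite{JW} for random initial positions; subsequential convergence to weak solutions is due to Schochet \cite{Sch}.
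The modulated energy method of Duerinckx and Serfaty \cite{Due,Ser} treats general configurations of identical vortices when $u$ is Lipschitz, and Rosenzweig \cite{Ros22} extended it to bounded vorticity; see \cite{HRS,JQWZ} for recent work at this level of regularity.
One cannot expect a stability estimate of this kind for $L^p$ vorticity, in view of the non-uniqueness results in \cite{Choi,HQSZ}.
Independent Brownian motions acting on the vortices do allow for unbounded vorticity \cite{FHM} and for circulations of both signs \cite{FHM,Wyn,FW}, but they turn the limit into the Navier--Stokes equations.

A common noise adds no viscous term to the Stratonovich equation. System \eqref{eq:vortices} with smooth $W$ was introduced by Flandoli, Gubinelli and Priola \cite{FGP}.
Its mean-field limit was obtained by Coghi and Maurelli \cite{CM20} for a regularized kernel, and by Rosenzweig \cite{Ros20} for the exact kernel and identical circulations; see also \cite{NRS}.
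In these works the noise is at least Lipschitz and the vorticity is bounded.
Variants with a viscous limit are studied in \cite{FL,SZ}.

When $W$ is rough, the limit equation behaves better than its deterministic counterpart. Coghi and Maurelli \cite{CM23} discovered that the noise \eqref{eq:cov} dissipates the $\dot H^{-1}$ norm, and deduced pathwise uniqueness for some classes of unbounded vorticities.
After the improvement in \cite{JL}, Bagnara and Galeati \cite{BG} proved uniqueness on $\R^2$ for all $\alpha\in(0,1)$ and all $\theta_0\in L^p\cap\dot H^{-1}$ with $p<\infty$ and
\begin{equation}\label{eq:pstar}
 p\ge p_\star\coloneqq\frac1{1-\alpha},
\end{equation}
the exponent $p_\star$ being critical for the scaling. Further properties of the solutions, and a theory on the torus for $L^2$ data, can be found in \cite{GLP,LT}.
These results are about the SPDE only. To our knowledge, it was not known whether its solutions are limits of \eqref{eq:vortices}, even for bounded vorticity.

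We show that they are, in the whole range \eqref{eq:pstar}. The starting point is the estimate for the nonlinearity on which \cite{BG} is based. The main new work is to control what the noise does to nearby vortices of opposite signs.

\subsection{Main results and comments}\label{subsec:main}

Let $D_N$ be the set of configurations $\bx=(x_1,\dots,x_N)\in\T^{2N}$ with distinct points. For $\bx\in D_N$ we put
\[
 d_i(\bx)\coloneqq\min_{j\ne i}|x_i-x_j|,\qquad d_*(\bx)\coloneqq\min_i d_i(\bx).
\]
Given the circulations and $\theta\in L^p$ with $p>1$, the \emph{modulated energy} is
\begin{equation}\label{eq:modulated}
 \cE_N(\bx,\theta)\coloneqq\ioff G(x-y)\,\xi(\mathrm dx)\,\xi(\mathrm dy),\qquad \xi=\frac1N\sum_i\gamma_i\delta_{x_i}-\theta .
\end{equation}
Solutions are defined in Section~\ref{subsec:ito}. System \eqref{eq:vortices} has a global solution without collisions from every $\bx\in D_N$, and the law of $X$ is unique (Proposition~\ref{prop:dynamics}). Equation \eqref{eq:euler} has a unique strong solution for every $\theta_0\in L^{p_\star}$ (Proposition~\ref{prop:euler}). Define
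\[
 \kappa_\star\coloneqq\min\Big\{\alpha,\frac{1-\alpha}3\Big\}\le\frac14 .
\]

\begin{theorem}[Mean-field limit]\label{thm:main}
Let $\alpha\in(0,1)$, $p\in[p_\star,\infty)$ and $\theta_0\in L^p(\T^2)$. Let $\bar\gamma,T>0$, $s>1$ and
\[
 0<\kappa<\frac{p-1}{p+1}\,\kappa_\star .
\]
There exist $C_1,C_2>0$, depending only on these data, with the following property. For every $N\ge2$, every $\gamma_1,\dots,\gamma_N\in[-\bar\gamma,\bar\gamma]$ and every solution $X$ of \eqref{eq:vortices} starting from $\bx\in D_N$, the solution $\theta$ of \eqref{eq:euler} driven by the same $W$ satisfies
\begin{equation}\label{eq:main}
 \sup_{t\in[0,T]}\E\|\mu^N_t-\theta_t\|_{\dot H^{-s}}^2\le C_1\,\cE_N(\bx,\theta_0)+C_2\,N^{-\kappa}\log\frac{2}{d_*(\bx)} .
\end{equation}
\end{theorem}

The seminorm in \eqref{eq:main} ignores the total circulation, which is conserved by both dynamics. Thus $\mu^N_t\to\theta_t$ as soon as the total circulations converge, $\cE_N(\bx,\theta_0)\to0$, and $d_*(\bx)\ge\exp(-N^{c})$ for some $c<\kappa$. Suitable configurations exist for every $\theta_0$.

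\begin{corollary}[Random sampling]\label{cor:iid}
In the setting of Theorem~\ref{thm:main}, assume $\theta_0\ne0$. Let $X^1_0,\dots,X^N_0$ be i.i.d.\ with density $|\theta_0|/\|\theta_0\|_{L^1}$ and let $\gamma_i=\|\theta_0\|_{L^1}\operatorname{sign}\theta_0(X^i_0)$. Then
\[
 \sup_{t\in[0,T]}\E\|\mu^N_t-\theta_t\|_{H^{-s}}^2\lesssim N^{-\kappa}.
\]
\end{corollary}

\begin{remark}[Comparison with previous works]
The closest result is \cite[Thm.~1.1]{Ros20}. It is set on $\R^2$ and assumes $\gamma_i\equiv1$, a bounded probability density $\theta_0$ and Lipschitz noise coefficients; its algebraic exponent decays exponentially in time. Theorem~\ref{thm:main} needs neither a sign condition nor boundedness, and its exponent does not depend on $T$. The roughness of $W$ is essential to our proof, so the two results concern different noises and neither contains the other.
For $\alpha=2/3$, the value corresponding to Richardson's law, we cover all vorticities in $L^3$. Any given $p>1$ is covered when $\alpha$ is small enough.
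\end{remark}

\begin{remark}[Spontaneous stochasticity]
Passive particles in a rough incompressible Kraichnan field are not functions of $W$, see \cite{LJR}. For this reason we work with probabilistically weak solutions of \eqref{eq:vortices}, and \eqref{eq:main} holds for all of them. Since $\theta$ is a function of $W$, any additional randomness in the trajectories disappears from $\mu^N$ in the limit.
\end{remark}

\begin{remark}[Intensity of the noise and rate]
Replacing $W$ by $\sqrt\nu\,W$ is equivalent to rescaling time and dividing $\gamma_i$ and $\theta$ by $\nu$. Hence the results hold for any positive intensity, however small. We do not claim that the exponent $\kappa$ is optimal. We work on the torus, where the entropy of a probability density is nonnegative, and do not treat $\R^2$.
\end{remark}

\subsection{Main ideas of proof}\label{subsec:ideas}

Let $\xi=\mu^N-\theta$. It\^o's formula gives
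\begin{equation}\label{eq:intro-balance}
 \frac{\mathrm d}{\mathrm dt}\E\,\cE_N=\E\ioff(u(x)-u(y))\cdot\nabla G(x-y)\,\xi\,\xi+\E\ioff\Tr[QD^2G](x-y)\,\xi\,\xi .
\end{equation}
Suppose for a moment that $\xi$ is a function, and let $w=K*\xi$. By \cite{CM23}, the last term is $-c\,\E\|\xi\|_{\dot H^{-\alpha}}^2$ up to lower order. The observation of \cite{BG} is that the first term should be written at the level of velocities, as $-2\langle w,(w\cdot\nabla)u\rangle$. The derivatives are then shared equally by the two copies of $\xi$, and the term is bounded by $\|\theta\|_{L^{p_\star}}\|\xi\|^2_{\dot H^{-\alpha}}$ for every $\alpha\in(0,1)$. The same identity is the stress-energy formula of \cite{Due,Ser}, where it is used with $\nabla u\in L^\infty$.

For point masses, the removal of the diagonal destroys the sign of the last term in \eqref{eq:intro-balance}. Its kernel behaves like $-|x|^{2\alpha-2}$, so a dipole of size $r$ contributes $+N^{-2}r^{2\alpha-2}$: the noise supplies energy by pulling the dipole apart. The total contribution of this type is a priori as large as
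\begin{equation}\label{eq:intro-dipoles}
 N^{-2}\sum_i d_i^{2\alpha-2}.
\end{equation}
We control it through the entropy of the law of $X$, in two steps.

First, the rough noise acts on the $i$-th vortex at least as strongly as an independent Brownian motion of variance $d_i^{2\alpha}$. Entropy production therefore bounds a weighted Fisher information. The use of Fisher information against close encounters goes back to \cite{FHM}, where the noises are independent and no weight appears. With the weight, a Hardy inequality bounds the time integral of \eqref{eq:intro-dipoles} by the initial entropy per vortex, which does not tend to zero. The same weighted inequalities show that the entropy becomes finite instantly, and this is what allows deterministic initial positions.

Second, we gain a power of $N$ from a cancellation. We decompose the kernel into contributions of small balls, using a profile with zero mean. Balls containing many vortices are rare, and the Hardy inequality improves on them. In a ball containing few vortices, the expected interaction would vanish if each vortex were uniformly distributed given the others, and a local Poincar\'e inequality bounds the deviation from uniformity. The outcome, Lemma~\ref{lem:screening}, says that vortices of opposite signs cannot screen each other for long. This restores the coercivity of the last term in \eqref{eq:intro-balance} in expectation, scale by scale.

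\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains the notions of solution and the estimates on the covariance and on the nonlinearity. Section~\ref{sec:entropy} deals with the vortex system alone and proves the entropy and screening bounds. Theorem~\ref{thm:main} and Corollary~\ref{cor:iid} are proved in Section~\ref{sec:meanfield}. Two technical proofs are given in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}

For $x\in\T^2$, $|x|$ is the distance from the origin, so that $|x|<1$. We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $y_\pm=\max\{\pm y,0\}$. The Fourier transform is taken with the kernel $e^{-2\pi ik\cdot x}$, both on $\T^2$ and on $\R^2$, and
\[
 \|f\|_{\dot H^s}^2=\sum_{k\ne0}|k|^{2s}|\hat f(k)|^2,\qquad \|f\|_{H^s}^2=|\hat f(0)|^2+\|f\|_{\dot H^s}^2 .
\]
Subscripts $\omega$ and $t$ refer to function spaces over $\Omega$ and $[0,T]$.

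Constants, including those implicit in $\lesssim$, may depend on $\alpha$, $T$, fixed auxiliary exponents and the parameter $\lambda$ introduced below. They never depend on $N$, on the positions, on the circulations, or on the quantities $M$ and $h$ used later.

We fix a smooth radial probability density $\chi$ supported in the unit ball, and set $\chi_\delta=\delta^{-2}\chi(\cdot/\delta)$ and $G^\delta=\chi_\delta*\chi_\delta*G$ for small $\delta$. Recall that $G+\frac1{2\pi}\log|x|$ is smooth near the origin. Since $\Delta G=1$ away from the origin, $\nabla G^\delta=\nabla G$ on $\{|x|\ge2\delta\}$. Moreover $|\nabla^lG^\delta(x)|\lesssim_l|x|^{-l}$ for $l\ge1$, uniformly in $\delta$.

\subsection{The equations in It\^o form}\label{subsec:ito}

We write $W=\sum_m\sigma_mB^m$, where $B^m$ are independent Brownian motions and $\sigma_m$ runs over the fields $\sqrt2|k|^{-2-\alpha}k^\perp\cos(2\pi k\cdot x)$ and $\sqrt2|k|^{-2-\alpha}k^\perp\sin(2\pi k\cdot x)$, with $k$ in a half lattice. Then $\sum_m\sigma_m(x)\otimes\sigma_m(y)=\sC(x-y)$, and $\sC(0)=c_0\Id$ by symmetry. Since $(\sigma_m\cdot\nabla)\sigma_m=0$, there is no It\^o correction in \eqref{eq:vortices}, while the one in \eqref{eq:euler} is $\frac{c_0}2\Delta\theta$. As usual for rough noise, the It\^o equations are taken as definitions.

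\begin{definition}\label{def:solution}
Let $(\Omega,\cF,\cF_t,\P)$ satisfy the usual conditions and let $B^m$ be independent $\cF_t$-Brownian motions.
\begin{enumerate}
\item[i)] A solution of \eqref{eq:vortices} is a continuous adapted process $X$, with $X_0\in D_N$, such that up to its exit time from $D_N$
\[
 \dd X^i=b_i(X)\dd t+\sum_m\sigma_m(X^i)\dd B^m,\qquad b_i(\bx)\coloneqq\frac1N\sum_{j\ne i}\gamma_jK(x_i-x_j).
\]
\item[ii)] A solution of \eqref{eq:euler} is an adapted, weakly continuous process $\theta\in L^\infty_{\omega,t}L^{p_\star}$ such that, for all $\varphi\in C^\infty(\T^2)$ and with $u=K*\theta$,
\begin{equation}\label{eq:weak}
 \dd\langle\theta,\varphi\rangle=\Big[-\langle u\otimes u,\nabla\nabla^\perp\varphi\rangle+\frac{c_0}2\langle\theta,\Delta\varphi\rangle\Big]\dd t+\sum_m\langle\theta,\sigma_m\cdot\nabla\varphi\rangle\dd B^m .
\end{equation}
\end{enumerate}
\end{definition}

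The first term in \eqref{eq:weak} is meaningful because $u\in W^{1,p_\star}\subset L^2$. For bounded $\theta$ it equals $\langle\theta,u\cdot\nabla\varphi\rangle$.

Throughout, $\eps_0>0$ is a small constant depending only on $\alpha$; the required smallness appears in the proofs of Lemma~\ref{lem:commutator} and Proposition~\ref{prop:euler}. We call a function $\theta$ \emph{$\lambda$-tame} if
\[
 \|(|\theta|-\lambda)_+\|_{L^{p_\star}}\le\eps_0 .
\]
Every $\theta\in L^{p_\star}$ is $\lambda$-tame for some $\lambda$. The next statement is the periodic version of \cite[Thm.~1.1]{BG}. We prove it in Appendix~\ref{app}, following the argument given there.

\begin{proposition}\label{prop:euler}
Let $\theta_0\in L^{p_\star}$. On any stochastic basis as above, \eqref{eq:euler} has exactly one solution in $L^2_{\omega,t}\dot H^{-\alpha}$ starting from $\theta_0$. It is adapted to the filtration of $W$, and almost surely
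\begin{equation}\label{eq:tails}
 \|(|\theta_t|-\lambda)_+\|_{L^{p_\star}}\le\|(|\theta_0|-\lambda)_+\|_{L^{p_\star}}\qquad\forall\,t\in[0,T],\ \lambda\ge0 .
\end{equation}
If $\theta_0$ is $\lambda$-tame and $\tilde\theta$ is the solution starting from $\tilde\theta_0\in L^{p_\star}$, then
\begin{equation}\label{eq:stability}
 \sup_{t\le T}\E\|\tilde\theta_t-\theta_t\|_{\dot H^{-1}}^2+\E\int_0^T\|\tilde\theta_t-\theta_t\|^2_{\dot H^{-\alpha}}\dd t\lesssim\|\tilde\theta_0-\theta_0\|_{\dot H^{-1}}^2 .
\end{equation}
\end{proposition}

By \eqref{eq:tails}, both tameness and bounds in $L^\infty$ are propagated in time.

\subsection{Estimates for the noise covariance}\label{subsec:cov}

We decompose kernels over scales in the manner of Fefferman and de la Llave \cite{FdL}, but with a profile of zero mean. Fix a real radial function $\phi\in C_c^\infty(B(0,1))$ with
\[
 \int\phi=0,\qquad\int\phi^2=\frac1{2\pi}.
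\]
For $r>0$, let $\Phi^r$ be the periodization of $(\phi*\phi)(\cdot/r)$. Then
\begin{equation}\label{eq:Phi}
 \widehat{\Phi^r}(k)=r^2|\hat\phi(rk)|^2\ge0,\qquad|\Phi^r(x)|\lesssim\one_{\{|x|\le2r\}}\min\{1,r^{-2}\}.
\end{equation}
Comparing Fourier coefficients, we find
\begin{equation}\label{eq:GU}
 G=\int_0^\infty\Phi^r\dr,\qquad\text{and}\qquad U\coloneqq\int_0^\infty r^{2\alpha-2}\Phi^r\dr\quad\text{satisfies}\quad\hat U(k)=c|k|^{-2\alpha}
\end{equation}
for $k\neq0$, with $c>0$ and $\hat U(0)=0$. The following is the periodic form of the coercivity found in \cite{CM23}; the proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
The matrix $Q$ is smooth away from the origin and $|\nabla^lQ(x)|\lesssim_l|x|^{2\alpha-l}$ for $l\ge0$. There is $c_1>0$ such that, away from the origin,
\[
 \Tr[QD^2G]=-c_1U+R,
\]
where $|\nabla^lR(x)|\lesssim_l|x|^{-l}$ for $l\ge0$, $\hat R(0)=0$ and $|\hat R(k)|\lesssim|k|^{-2}$.
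\end{lemma}

The diffusion matrix of \eqref{eq:vortices} is $A(\bx)\coloneqq(\sC(x_i-x_j))_{i,j\le N}$. The next lemma is a form of local nondeterminism; see \cite{Pitt}, and \cite{Hak} for estimates of this kind in the Kraichnan model. It matters here that the constant is independent of $N$.

\begin{lemma}\label{lem:elliptic}
There is $c\in(0,1)$ such that $v\cdot A(\bx)v\ge c\sum_id_i^{2\alpha}|v_i|^2$ for all $\bx\in D_N$ and $v\in(\R^2)^N$.
\end{lemma}

\begin{proof}
We have $v\cdot Av=\sum_{k\ne0}|k|^{-2-2\alpha}|P_k^\perp\sum_iv_ie^{-2\pi ik\cdot x_i}|^2$. Hence, for any smooth divergence-free field $V$ with zero mean,
\begin{equation}\label{eq:duality}
 \sum_iv_i\cdot V(x_i)\le(v\cdot Av)^{1/2}\|V\|_{\dot H^{1+\alpha}} .
\end{equation}
Take $\zeta\in C_c^\infty(B(0,1/2))$ equal to $1$ near the origin, and set
\[
 V_i(x)=-\nabla^\perp\Big[v_i^\perp\cdot(x-x_i)\,\zeta\Big(\frac{x-x_i}{d_i}\Big)\Big],\qquad V=\sum_id_i^{2\alpha}V_i .
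\]
The $V_i$ have disjoint supports and $V_i(x_i)=v_i$. Interpolation between $\dot H^1$ and $\dot H^2$ gives $\|V_i\|_{\dot H^{1+\alpha}}\lesssim d_i^{-\alpha}|v_i|$. Up to a constant, $\|V\|^2_{\dot H^{1+\alpha}}$ is the integral of $|\nabla V(x+y)-\nabla V(x)|^2|y|^{-2-2\alpha}$ over $\T^2\times\R^2$. For given $x,y$, at most two of the $V_i$ contribute to this difference. Therefore
\[
 \|V\|^2_{\dot H^{1+\alpha}}\le2\sum_id_i^{4\alpha}\|V_i\|^2_{\dot H^{1+\alpha}}\lesssim\sum_id_i^{2\alpha}|v_i|^2=\sum_iv_i\cdot V(x_i),
\]
and \eqref{eq:duality} concludes the proof.
\end{proof}

\subsection{Functional estimates for the nonlinearity}

Identity \eqref{eq:stress} and estimate \eqref{eq:tril-critical} below are the tools we borrow from \cite[Sec.~2.4]{BG}.

\begin{lemma}\label{lem:trilinear}
Let $\theta\in L^{p_\star}$ and $u=K*\theta$. If $\xi$ is smooth and $w=K*\xi$, then
\begin{equation}\label{eq:stress}
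 \iint(u(x)-u(y))\cdot\nabla G(x-y)\,\xi(x)\xi(y)\dd x\dd y=-2\langle w,(w\cdot\nabla)u\rangle .
\end{equation}
Now let $w$ be any vector field with zero mean. If $\theta$ is $\lambda$-tame, then
\begin{equation}\label{eq:tril-critical}
 \int|\nabla u||w|^2\le C_0\eps_0\|w\|_{\dot H^{1-\alpha}}^2+C_\lambda\|w\|_{L^2}^2,
\end{equation}
where $C_0$ depends only on $\alpha$. If $|\theta|\le M$ and $a\in(0,1)$, then
\begin{equation}\label{eq:tril-bounded}
 \int|\nabla u||w|^2\le C_aM\|w\|^2_{\dot H^a}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla G*\xi=w^\perp$, the left side of \eqref{eq:stress} is $2\langle u,\xi w^\perp\rangle$. We have $(w\cdot\nabla)w=\frac12\nabla|w|^2+(\xi-\hat\xi(0))w^\perp$, and $u$ is orthogonal to gradients, in particular to $w^\perp$. So the left side equals $2\langle u,(w\cdot\nabla)w\rangle$, and we integrate by parts.

For $a\in(0,1)$, H\"older's inequality, the Calder\'on--Zygmund estimate and the embedding $\dot H^a\subset L^{2/(1-a)}$ give
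\[
 \int|\nabla u||w|^2\lesssim_a\|\theta\|_{L^{1/a}}\|w\|^2_{\dot H^a}.
\]
This proves \eqref{eq:tril-bounded}. For \eqref{eq:tril-critical}, split $\theta$ into its truncation at level $\lambda$ and a remainder of $L^{p_\star}$ norm at most $\eps_0$. Apply the last bound with $a=1-\alpha$ to the remainder. Apply it with $a=(1-\alpha)/2$ to the truncation, and then use $\|w\|_{\dot H^a}^2\le\|w\|_{L^2}\|w\|_{\dot H^{1-\alpha}}$ and Young's inequality.
\end{proof}

\section{Entropy estimates for the vortex system}\label{sec:entropy}

In this section $N\ge64$ and $|\gamma_i|\le M$, except that Proposition~\ref{prop:dynamics}~i) and its proof are valid for all $N\ge 2$. For $1\le n\le N-1$, let $d_{i,n}(\bx)$ be the distance from $x_i$ to the $n$-th closest of the other points, so that $d_{i,1}=d_i$. The entropy of a probability density $F$ on $\T^{2N}$ is $\cH(F)\coloneqq\int F\log F\ge0$. When $F$ is smooth and positive, we also set
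\[
 I(F)\coloneqq\sum_i\int d_i^{2\alpha}|\nabla_i\sqrt F|^2,\qquad\cJ(F)\coloneqq NI(F)+N^{2-\alpha}.
\]

\begin{lemma}\label{lem:hardy}
For every smooth positive probability density $F$ and $1\le n\le N-1$,
\begin{align}
 \sum_i\int d_{i,n}^{2\alpha-2}F&\lesssim n^{\alpha-1}\cJ(F),\label{eq:hardy}\\
 \cH(F)&\le\frac N{1-\alpha}\log\big(C+CN^{\alpha-1}I(F)\big).\label{eq:logsob}
\end{align}
For every probability density $F$,
\begin{equation}\label{eq:logmoment}
 \sum_i\int\log(1/d_i)\,F\le2\cH(F)+CN\log N .
\end{equation}
\end{lemma}

\begin{proof}
We use O'Neil's inequalities in Lorentz spaces \cite{ON}: for exponents $q,q_1,q_2\in(1,\infty)$, the product maps $L^{q_1,\infty}\times L^{q_2,2}$ into $L^{q,2}$ if $1/q=1/q_1+1/q_2$, and the convolution does so if $1+1/q=1/q_1+1/q_2$.

Fix $i$, freeze the variables $x_j$ with $j\ne i$, and regard $f=\sqrt F$ and $d_{i,n}$ as functions of $x_i$. Each point of $\{d_{i,n}\le y\}$ lies in at least $n$ of the balls $\bar B(x_j,y)$, so this set has measure at most $\pi Ny^2/n$. Consequently
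\begin{equation}\label{eq:weaknorms}
 \|d_i^{-\alpha}\|_{L^{2/\alpha,\infty}}^2\lesssim N^{\alpha},\qquad\|d_{i,n}^{\alpha-1}\|^2_{L^{2/(1-\alpha),\infty}}\lesssim(N/n)^{1-\alpha}.
\end{equation}
Since $|f-\hat f(0)|\le|\nabla G|*|\nabla f|$ and $\nabla G\in L^{2,\infty}$, the first bound gives
\begin{equation}\label{eq:sobolev}
 \|f\|^2_{L^{2/\alpha,2}}\lesssim\|\nabla f\|^2_{L^{2/(1+\alpha),2}}+\|f\|_{L^2}^2\lesssim N^\alpha\|d_i^\alpha\nabla f\|_{L^2}^2+\|f\|^2_{L^2}.
\end{equation}
The second bound in \eqref{eq:weaknorms} gives $\int d_{i,n}^{2\alpha-2}f^2\dd x_i\lesssim(N/n)^{1-\alpha}\|f\|^2_{L^{2/\alpha,2}}$. Integrating in the frozen variables and summing over $i$, we obtain \eqref{eq:hardy}.

Next, let $\Ent_i(F)=\int f^2\log(f^2/\|f\|_{L^2}^2)\dd x_i$. By Jensen's inequality,
\[
 \Ent_i(F)\le\frac{\|f\|_{L^2}^2}{1-\alpha}\log\frac{\|f\|^2_{L^{2/\alpha}}}{\|f\|^2_{L^2}} .
\]
Tensorization of entropy \cite[Prop.~5.6]{Led} states that $\cH(F)\le\sum_i\int\Ent_i(F)$. Estimate \eqref{eq:logsob} follows from \eqref{eq:sobolev}, the inclusion $L^{2/\alpha,2}\subset L^{2/\alpha}$, and concavity of the logarithm, used first in the frozen variables and then in $i$.

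Finally, let $d_i^<=\min_{j<i}|x_i-x_j|$ and $d_i^>=\min_{j>i}|x_i-x_j|$, with $d_1^<=d_N^>=1$. Then $\log(1/d_i)\le\log(1/d_i^<)+\log(1/d_i^>)$. We have $\int(d_i^<)^{-1}\dd x_i\le C\sqrt N$, so integrating successively in $x_N,\dots,x_1$ gives $\int\prod_i(d_i^<)^{-1}\le(C\sqrt N)^N$. The same holds for $d_i^>$. Now \eqref{eq:logmoment} follows from the inequality $\int gF\le\cH(F)+\log\int e^g$.
\end{proof}

The interaction between the vortices at scale $r$ is measured by
\[
 \Pi(r,\bx)\coloneqq\sum_{i\ne j}\gamma_i\gamma_j\Phi^r(x_i-x_j).
\]
It is negative when opposite charges screen each other at that scale. The next lemma is the central estimate of the paper. A direct use of \eqref{eq:hardy} would not give the decaying factor.

\begin{lemma}[Screening]\label{lem:screening}
Let $\kappa'<(1-\alpha)/3$. For every smooth positive probability density $F$,
\[
 \int_0^{1/8}r^{2\alpha-2}\Big(\int\Pi(r,\cdot)\,F\Big)_-\dr\lesssim M^2N^{-\kappa'}\cJ(F).
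\]
\end{lemma}

\begin{proof}
Let $n=\lceil N^{1/3}\rceil$. For $r\le1/8$ and $z\in\T^2$, put $B=B(z,r)$ and $\phi_i=\gamma_i\phi((x_i-z)/r)$. Then
\[
 \Pi(r,\bx)=r^{-2}\int_{\T^2}\sum_{i\ne j}\phi_i\phi_j\dd z .
\]
We call $z$ \emph{crowded} if $B(z,3r)$ contains more than $n$ points of $\bx$, and \emph{sparse} otherwise. Accordingly we split $\Pi=\Pi^{\rm cr}+\Pi^{\rm sp}$.

\textit{Step 1: Crowded balls.} We use $\sum_{i\ne j}\phi_i\phi_j\ge-\sum_i\phi_i^2$. If $z$ is crowded and $x_i\in B$, then $d_{i,n}\le4r$. Hence $\Pi^{\rm cr}\ge-CM^2\sum_i\one_{\{d_{i,n}\le4r\}}$, and \eqref{eq:hardy} gives
\begin{equation}\label{eq:crowded}
 \int_0^{1/8}r^{2\alpha-2}\Big(\int\Pi^{\rm cr}F\Big)_-\dr\lesssim M^2\sum_i\int d_{i,n}^{2\alpha-2}F\lesssim M^2n^{\alpha-1}\cJ(F).
\end{equation}

\textit{Step 2: One sparse ball.} Let $n_i$ be the number of $j\ne i$ with $x_j\in B(z,3r)$. When $\phi_i\ne0$, the point $z$ is sparse if and only if $n_i<n$. Therefore
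\[
 \Pi^{\rm sp}=r^{-2}\int\sum_i\phi_iT_i\dd z,\qquad T_i\coloneqq\one_{\{n_i<n\}}\sum_{j\ne i}\phi_j .
\]
The factor $T_i$ does not depend on $x_i$, and $|T_i|\lesssim Mn_i$.

Fix $\beta\in(\alpha,1)$ and freeze the variables $x_j$, $j\ne i$, in such a way that $T_i\ne0$. Then one of the frozen points lies in $B$. So for $x_i\in B$ we have $d_i\le2r$, and $d_i$ is the distance to the $n_i$ frozen points in $B(z,3r)$. Splitting the integral according to whether $d_i\le r/\sqrt{n_i}$, we get
\[
 \int_Bd_i^{-2\beta}\dd x_i\lesssim n_i^\beta r^{2-2\beta}.
\]
Let $f=\sqrt F$ and let $f_B$ be its average over $x_i\in B$. The Sobolev--Poincar\'e inequality in a disc, whose constant is scale invariant, yields
\[
 \|f-f_B\|_{L^2(B)}\lesssim\|\nabla_if\|_{L^1(B)}\lesssim n_i^{\beta/2}r^{1-\beta}\|d_i^\beta\nabla_if\|_{L^2(B)} .
\]
Since $\phi$ has zero mean,
\[
 \Big|\int\phi_if^2\dd x_i\Big|=\Big|\int_B\phi_i(f^2-f_B^2)\dd x_i\Big|\lesssim M\|f-f_B\|_{L^2(B)}\|f\|_{L^2(B)} .
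\]
Moreover, if $x_i\in B$ and $n_i<n$, then $d_{i,l}\le4r$ for all $l\le n_i$, so that
\[
 n_i^{2+\beta}\lesssim\Lambda_i(r)\coloneqq\sum_{l=1}^nl^{1+\beta}\one_{\{d_{i,l}\le4r\}} .
\]
We combine these bounds and integrate in the frozen variables. By Cauchy--Schwarz,
\begin{equation}\label{eq:oneball}
 \Big|\int\phi_iT_iF\Big|\lesssim M^2r^{1-\beta}\Big(\int\one_{\{x_i\in B,\ d_i\le2r\}}\,d_i^{2\beta}|\nabla_if|^2\Big)^{\frac12}\Big(\int\one_{\{x_i\in B\}}\Lambda_i(r)F\Big)^{\frac12}.
\end{equation}

\textit{Step 3: Summation.} Note that $r^{-2}\int\one_{\{x_i\in B(z,r)\}}\dd z=\pi$ and $r^{2\alpha-2}r^{1-\beta}=r^{\alpha-\beta}r^{\alpha-1}$. Applying Cauchy--Schwarz in $(i,z,r)$ to \eqref{eq:oneball}, we obtain
\begin{multline*}
 \int_0^{1/8}r^{2\alpha-2}\Big|\int\Pi^{\rm sp}F\Big|\dr\\
 \lesssim M^2\Big(\sum_i\int d_i^{2\beta}|\nabla_if|^2\int_{d_i/2}^\infty r^{2\alpha-2\beta}\dr\Big)^{\frac12}\Big(\sum_i\int F\int_0^\infty r^{2\alpha-2}\Lambda_i(r)\dr\Big)^{\frac12}.
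\end{multline*}
As $\beta>\alpha$, the first bracket is a constant multiple of $I(F)\le\cJ(F)/N$. By \eqref{eq:hardy}, the second is at most
\[
 C\sum_{l=1}^nl^{1+\beta}l^{\alpha-1}\cJ(F)\lesssim n^{1+\alpha+\beta}\cJ(F).
\]
The sparse balls thus contribute at most $CM^2N^{-(2-\alpha-\beta)/6}\cJ(F)$. Together with \eqref{eq:crowded}, this proves the lemma if $\beta$ is close enough to $\alpha$.
\end{proof}

We now turn to the dynamics. The argument excluding collisions follows \cite{DP,FGP}, and the proof of ii) is a version of Nash's argument.

\begin{proposition}\label{prop:dynamics}
\begin{enumerate}
\item[i)] For every probability measure on $D_N$, there is a solution of \eqref{eq:vortices} on some stochastic basis with this initial law. Every solution stays in $D_N$ for all times, and its law is determined by the initial law.
\item[ii)] For $t>0$, $X_t$ has a density $F_t$, and $\cH(F_t)\le CN\log(2+N/t)$.
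\item[iii)] Suppose that $X_0$ has a density with $\cH(F_0)\le Nh$, where $h\ge1$. Then $\cH(F_t)\le Nh$ for all $t$, and for every $\kappa'<(1-\alpha)/3$
\begin{align}
 \E\int_0^Td_*(X_t)^{2\alpha-2}\dd t&\lesssim hN^2,\label{eq:dstar}\\
 \int_0^T\int_0^{1/8}r^{2\alpha-2}\big(\E\,\Pi(r,X_t)\big)_-\dr\dd t&\lesssim hM^2N^{2-\kappa'}.\label{eq:screen-dyn}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: Approximation.} On $D_N$, the coefficients $A$ and $b$ are smooth and divergence free, so the generator is $\cL=\frac12\dive(A\nabla)+b\cdot\nabla$. For small $\eps>0$, take a smooth $\zeta^\eps:\T^{2N}\to[0,1]$, equal to $1$ on $\{d_*\ge\eps\}$ and compactly supported in $D_N$. Let $A^\eps=\zeta^\eps A+(1-\zeta^\eps)\Id$, define $b^\eps$ by replacing $G$ with $G^{\eps/2}$ in $b$, and set
\[
 \cL^\eps=\tfrac12\dive(A^\eps\nabla)+b^\eps\cdot\nabla .
\]
This operator is smooth and uniformly elliptic, and it agrees with $\cL$ on $\{d_*>\eps\}$. The bound of Lemma~\ref{lem:elliptic} holds for $A^\eps$ with the same constant. The associated diffusion $X^\eps$ preserves Lebesgue measure and has a smooth positive transition density $p^\eps_t$.

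Let $\tau_\eps$ be the hitting time of $\{d_*\le\eps\}$. By localization of martingale problems \cite[Ch.~4, Thm.~6.1]{EK}, any solution of \eqref{eq:vortices} stopped at $\tau_\eps$ has the same law as $X^\eps$ stopped at $\tau_\eps$, if the initial laws agree. Likewise, the processes $X^\eps$ for different $\eps$ are consistent up to these times.

\textit{Step 2: No collisions.} Let $\Psi(\bx)=\sum_{i\ne j}(G(x_i-x_j)-\min G)\ge0$. The function $\cL\Psi$ is a linear combination of the terms
\[
 \Tr[QD^2G](x_i-x_j)\qquad\text{and}\qquad K(x_i-x_l)\cdot\nabla G(x_i-x_j),\quad j,l\ne i .
\]
Those with $l=j$ vanish, and all the others belong to $L^1(\T^{2N})$. Start $X^\eps$ from Lebesgue measure. By It\^o's formula and stationarity,
\[
 \E\Psi(X^\eps_{T\wedge\tau_\eps})\le\|\Psi\|_{L^1}+T\|\cL\Psi\|_{L^1}.
\]
Since $\Psi\gtrsim\log(1/\eps)$ on $\{d_*\le\eps\}$, the monotone limit of $\P_{\mathbf y}(\tau_\eps\le T)$ as $\eps\to0$ is zero for almost every starting point $\mathbf y$. For any $\bx\in D_N$ and $\eps<\eps'<d_*(\bx)$, the Markov property gives
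\[
 \P_\bx(\tau_\eps\le T)\le\P_\bx(\tau_{\eps'}\le t)+\int p^{\eps'}_t(\bx,\mathbf y)\,\P_{\mathbf y}(\tau_\eps\le T)\dd\mathbf y .
\]
Letting $\eps\to0$ and then $t\to0$, we see that $\P_\bx(\tau_\eps\le T)\to0$ for every $\bx\in D_N$.

Hence the laws of $X^\eps$ on $C([0,T];\T^{2N})$ converge in total variation, for every $T$. The limit is the law of any solution of \eqref{eq:vortices}, and it solves the martingale problem for $\cL$.

To recover the noise, write $A=\Sigma\Sigma^*$, where $\Sigma(\bx):\ell^2\to\R^{2N}$ has entries $\sigma_m(x_i)$. Let $Z$ be the martingale part of the limit process and let $\tilde B$ be an independent cylindrical Brownian motion. By L\'evy's theorem,
\[
 (B^m)_m\coloneqq\int\Sigma^*A^{-1}\dd Z+\int(\Id-\Sigma^*A^{-1}\Sigma)\dd\tilde B
\]
is a cylindrical Brownian motion, and $Z^i=\sum_m\int\sigma_m(X^i)\dd B^m$. This proves i).

\textit{Step 3: Entropy.} Let $F^\eps_t$ be the density of $X^\eps_t$. Since $\dive b^\eps=0$, for $t>0$ we have
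\begin{equation}\label{eq:production}
 \frac{\mathrm d}{\mathrm dt}\cH(F^\eps_t)=-2\int\nabla\sqrt{F^\eps_t}\cdot A^\eps\nabla\sqrt{F^\eps_t}\le-cI(F^\eps_t).
\end{equation}
Set $y=(1-\alpha)\cH(F^\eps_t)/N$. By \eqref{eq:logsob}, $y'\le-cN^{-\alpha}e^y$ as long as $e^y$ exceeds a fixed constant. As $y$ is nonincreasing, this gives $e^{y(t)}\lesssim1+N^\alpha/t$. By Step 2, $F^\eps_t\to F_t$ in $L^1$, and ii) follows from lower semicontinuity of the entropy.

In case iii), Jensen's inequality gives $\cH(F^\eps_t)\le Nh$, and \eqref{eq:production} then gives $\int_0^T\cJ(F^\eps_t)\dd t\lesssim hN^2$. We apply \eqref{eq:hardy} with $n=1$ and Lemma~\ref{lem:screening} to $F^\eps_t$. Since $\Pi(r,\cdot)$ is bounded, $\int\Pi F^\eps_t\to\int\Pi F_t$ for each $r$ and $t$. Fatou's lemma yields \eqref{eq:dstar} and \eqref{eq:screen-dyn}.
\end{proof}

\section{Mean-field convergence}\label{sec:meanfield}

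We first compare the vortices with a bounded solution, keeping track of its size. Until the proof of Theorem~\ref{thm:main}, we assume that $N\ge64$, $1\le M\le N^{1/4}$, and that $X$ and $\theta$ are solutions of \eqref{eq:vortices} and \eqref{eq:euler} on the same basis, possibly with random initial data, such that almost surely
\begin{equation}\label{eq:standing}
 |\gamma_i|\le M,\qquad|\theta_t|\le M,\qquad\theta_t\text{ is $\lambda$-tame for all }t\in[0,T].
\end{equation}
The circulations are deterministic. The bound $M$ will enter only the error terms, while the Gr\"onwall constant will depend on $\lambda$.

Given $s>1$, we fix exponents $\ell$, $a$ and two very small scales $\eta$, $\rho$ by
\begin{equation}\label{eq:parameters}
 \ell=\max\Big\{\frac4{1-\alpha},\frac1{4(s-1)}\Big\},\qquad a=\frac1{8\ell},\qquad\eta=N^{-\ell},\qquad\rho=\eta^2 .
\end{equation}
In particular $a\le(1-\alpha)/2$. We write $\xi=\mu^N-\theta$ and $\cE=\cE_N(X,\theta)$, and omit the time variable when possible. Define
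\[
 S(r)\coloneqq\iint\Phi^r(x-y)\,\xi\,\xi=\sum_kr^2|\hat\phi(rk)|^2|\hat\xi(k)|^2\ge0,\qquad S^\circ(r)\coloneqq\ioff\Phi^r(x-y)\,\xi\,\xi,
\]
and
\[
 Y\coloneqq\int_\rho^\infty S(r)\dr .
\]
By \eqref{eq:Phi}, $Y$ is bounded by a deterministic constant depending on $N$, and
\begin{align}
 0\le S(r)-S^\circ(r)&\lesssim M^2N^{-1}\min\{1,r^{-2}\}&&\text{for all }r>0,\label{eq:diagonal}\\
 S^\circ(r)&\ge N^{-2}\Pi(r,X)-CM^2r^2&&\text{for }r\le1/8.\label{eq:cross}
\end{align}
We also introduce the kernel $J(x,y)\coloneqq(u(x)-u(y))\cdot\nabla G(x-y)+R(x-y)$ and the quantities
\[
 \cN\coloneqq\ioff J(x,y)\,\xi\,\xi,\qquad\cD\coloneqq\ioff U(x-y)\,\xi\,\xi=\int_0^\infty r^{2\alpha-2}S^\circ(r)\dr .
\]
Since $\|u\|_{C^{1-a}}\lesssim M$, we have $|J(x,y)|\lesssim M|x-y|^{-a}$. Moreover
\begin{equation}\label{eq:crude}
 \ioff|x-y|^{-q}\,|\xi|\,|\xi|\lesssim_qM^2d_*^{-q}\qquad\text{for }q\in[0,2).
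\end{equation}
In the same way,
\begin{equation}\label{eq:crude2}
 |\cE|\lesssim M^2\log(2/d_*),\qquad|\cN|+\int_0^\infty r^{2\alpha-2}|S^\circ(r)|\dr\lesssim M^3d_*^{2\alpha-2}.
\end{equation}

\begin{lemma}[Balance of the modulated energy]\label{lem:balance}
Let $\tau\le T$ be a stopping time such that $\E\int_0^\tau d_*^{2\alpha-2}\dd t<\infty$, and assume $\E|\cE_0|<\infty$. Then
\[
 \E\,\cE_\tau=\E\,\cE_0+\E\int_0^\tau(\cN_t-c_1\cD_t)\dd t .
\]
\end{lemma}

\begin{proof}
Define $\cE^\delta$ as in \eqref{eq:modulated} with $G^\delta$ in place of $G$. It differs from $\sum_k\widehat{G^\delta}(k)|\hat\xi(k)|^2$ by a constant. Let $v^\delta=\nabla G^\delta*\xi$. It\^o's formula for the Fourier coefficients of $\xi$ gives
\begin{align*}
 \dd\cE^\delta={}&\iint\Big[(u(x)-u(y))\cdot\nabla G^\delta(x-y)+\Tr[QD^2G^\delta](x-y)\Big]\xi\,\xi\dd t\\
 &+\frac2N\sum_i\gamma_i\,v^\delta(X^i)\cdot\big(b_i(X)-u(X^i)\big)\dd t+\dd Z^\delta,
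\end{align*}
where
\[
 \dd Z^\delta=\sum_m\iint(\sigma_m(x)-\sigma_m(y))\cdot\nabla G^\delta(x-y)\,\xi\,\xi\dd B^m .
\]
All these kernels vanish on the diagonal.

Almost surely, $d_*$ is bounded away from zero on $[0,T]$. Along such a path we let $\delta\to0$. Then $\cE^\delta\to\cE$, and the first double integral tends to $\cN-c_1\cD$ by dominated convergence and Lemma~\ref{lem:kernel}. Also $v^\delta(X^i)\to(b_i(X)-u(X^i))^\perp$ uniformly in time, so the sum over $i$ tends to zero. Hence
\[
 Z^\delta_\tau\to\cE_\tau-\cE_0-\int_0^\tau(\cN_t-c_1\cD_t)\dd t\qquad\text{almost surely.}
\]
Next, $\sum_m|\sigma_m(x)-\sigma_m(y)|^2=2\Tr Q(x-y)\lesssim|x-y|^{2\alpha}$. By Minkowski's inequality and \eqref{eq:crude} with $q=1-\alpha$, we get $[Z^\delta]_\tau\lesssim M^4\int_0^\tau d_*^{2\alpha-2}\dd t$. The variables $Z^\delta_\tau$ are therefore centered and bounded in $L^2_\omega$, so their limit is integrable and centered. The time integral is integrable by \eqref{eq:crude2}.
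\end{proof}

The next two lemmas are pathwise estimates at a fixed time. Both use the following comparison. If $g\ge0$ is nondecreasing and $g(2y)\le4g(y)$, then
\begin{equation}\label{eq:comparison}
 \sum_{0<|k|\le1/\rho}g(|k|)|k|^{-2}|\hat\xi(k)|^2\le C_\phi\int_\rho^\infty g(1/r)S(r)\dr,
\end{equation}
where $C_\phi$ depends only on $\phi$. To see this, keep for each $k$ only the range $1\le r|k|\le2$ on the right side, and note that the analytic function $\hat\phi$ does not vanish identically on an annulus.

\begin{lemma}[Coercivity]\label{lem:coercive}
We have
\begin{align}
 \|\xi\|^2_{\dot H^{-s}}&\lesssim Y+M^2N^{-1},\label{eq:coercive1}\\
 Y&\le\cE+CM^2N^{-2}\sum_i\log(1/d_i)+CM^2N^{-1}\log N .\label{eq:coercive2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:coercive1}, use \eqref{eq:comparison} with $g=1$. The frequencies $|k|>1/\rho$ contribute at most $CM^2\rho^{2s-2}\le CM^2/N$, because $|\hat\xi|\le2M$.

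For \eqref{eq:coercive2}, recall from \eqref{eq:GU} that $\cE=\int_0^\infty S^\circ(r)\dr$. By \eqref{eq:diagonal}, the part $r\ge\rho$ is at least $Y-CM^2N^{-1}\log N$. For $r<\rho$ we argue as in Onsager's inequality \cite{Ons}. Only the vortices with $d_i\le2r$ contribute to $\Pi(r,X)$, and $\Phi^r$ is positive definite. Restoring the diagonal terms of these vortices gives
\[
 \Pi(r,X)\ge-CM^2\#\{i:d_i\le2r\}.
\]
We insert this in \eqref{eq:cross} and integrate over $r<\rho$.
\end{proof}

\begin{lemma}[Nonlinear term]\label{lem:commutator}
There is a deterministic function $\mathfrak m\ge0$, with $\mathfrak m(r)\le c_1r^{2\alpha-2}$ and $\mathfrak m(r)\lesssim Mr^{-2a}$, such that
\[
 \cN\le\int_\rho^\infty\mathfrak m(r)S(r)\dr+CY+CM^3\big(N^{-1/2}+N^{-2}d_*^{\alpha-1}\big).
\]
\end{lemma}

\begin{proof}
\textit{Step 1: Smearing.} As in \cite{Ser}, we first smear the charges. Let $\xi_\eta=\chi_\eta*\xi$, and let $J_\eta$ be the convolution of $J$ with $\chi_\eta$ in both variables. Then $\iint J_\eta\,\xi\,\xi=\iint J\,\xi_\eta\,\xi_\eta$.

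If $|x-y|\le4\eta$, then $|J_\eta(x,y)|\lesssim M\eta^{-a}$. If $|x-y|>4\eta$, the H\"older bound on $u$ and the bounds on $D^2G$ and $\nabla R$ give $|J-J_\eta|(x,y)\lesssim M\eta^{1-a}|x-y|^{-1}$. In both cases, for $x\ne y$,
\[
 |J-J_\eta|(x,y)\lesssim M\eta^{1-\alpha-a}|x-y|^{\alpha-1}\le MN^{-2}|x-y|^{\alpha-1},
\]
by \eqref{eq:parameters}. The diagonal contributes at most $CM^3N^{-1}\eta^{-a}\le CM^3N^{-1/2}$ to $\iint J_\eta\,\xi\,\xi$. With \eqref{eq:crude}, we obtain
\[
 \cN\le\iint J\,\xi_\eta\,\xi_\eta+CM^3\big(N^{-1/2}+N^{-2}d_*^{\alpha-1}\big).
\]

\textit{Step 2: The smeared term.} Let $w=K*\xi_\eta$. By \eqref{eq:stress} and Lemma~\ref{lem:kernel},
\[
 \iint J\,\xi_\eta\,\xi_\eta\le2\int|\nabla u||w|^2+C\|w\|_{L^2}^2 .
\]
Set $g(y)=\min\{C_0\eps_0y^{2-2\alpha},C_aMy^{2a}\}$. Write $w=w_1+w_2$, where $w_1$ contains the frequencies $k$ at which the minimum in $g(|k|)$ is attained by the first entry. We apply \eqref{eq:tril-critical} to $w_1$ and \eqref{eq:tril-bounded} to $w_2$, and find
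\[
 \iint J\,\xi_\eta\,\xi_\eta\le\sum_{k\ne0}\big(4g(|k|)+C\big)|k|^{-2}|\hat\chi(\eta k)|^2|\hat\xi(k)|^2 .
\]
For $|k|>1/\rho$ we have $\eta|k|\ge|k|^{1/2}$, so $|\hat\chi(\eta k)|^2\lesssim|k|^{-4}$. These frequencies contribute at most $CM^3\rho$. To the others we apply \eqref{eq:comparison}, once with $g$ and once with the constant function. This gives the claim with $\mathfrak m(r)=4C_\phi\,g(1/r)$, provided that $4C_\phi C_0\eps_0\le c_1$.
\end{proof}

\begin{proposition}\label{prop:main}
Assume \eqref{eq:standing}, and suppose that $X_0$ has a density with $\cH(F_0)\le Nh$, where $h\ge1$. Let $\kappa'\in(0,\kappa_\star)$ and $\cR\coloneqq hM^2N^{-\kappa'}$. Then
\[
 \sup_{t\le T}\E Y_t\le e^{CT}\big(\E\,\cE_0+C\cR\big).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:logmoment}, \eqref{eq:dstar} and \eqref{eq:crude2}, Lemma~\ref{lem:balance} applies to every deterministic time $t\le T$, and we may exchange $\E$ with the integral over scales. Let $e_t(r)=\E S^\circ_t(r)$.

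\textit{Step 1: The negative part of the dissipation.} For $r\ge N^{-1/2}$, \eqref{eq:diagonal} and $S\ge0$ give $e_t(r)_-\lesssim M^2/N$. For $r<N^{-1/2}\le1/8$, we use \eqref{eq:cross} and \eqref{eq:screen-dyn}. Altogether,
\begin{equation}\label{eq:negative}
 \int_0^T\int_0^\infty r^{2\alpha-2}e_t(r)_-\dr\dd t\lesssim M^2N^{-\alpha}+hM^2N^{-\kappa'}\lesssim\cR .
\end{equation}

\textit{Step 2: Absorption.} By \eqref{eq:diagonal}, $\E S_t(r)\le e_t(r)_++CM^2/N$. Using the two bounds on $\mathfrak m$ and $\rho^{-2a}=N^{1/2}$, we get
\[
 \int_\rho^\infty\mathfrak m(r)\,\E S_t(r)\dr\le c_1\int_0^\infty r^{2\alpha-2}e_t(r)_+\dr+CM^3N^{-1/2}.
\]
Since $e_+-e=e_-$, Lemma~\ref{lem:commutator} gives, for almost every $t$,
\[
 \E[\cN_t-c_1\cD_t]\le c_1\int_0^\infty r^{2\alpha-2}e_t(r)_-\dr+C\,\E Y_t+CM^3\big(N^{-1/2}+N^{-2}\,\E\,d_*^{\alpha-1}\big).
\]
By \eqref{eq:dstar} and Cauchy--Schwarz, $\E\int_0^Td_*^{\alpha-1}\dd t\lesssim hN$. Also $M^3N^{-1/2}\le M^2N^{-1/4}\le\cR$. Lemma~\ref{lem:balance} and \eqref{eq:negative} therefore yield
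\[
 \E\,\cE_t\le\E\,\cE_0+C\int_0^t\E Y_{t'}\dd t'+C\cR .
\]

\textit{Step 3: Conclusion.} Since $\cH(F_t)\le Nh$, estimates \eqref{eq:coercive2} and \eqref{eq:logmoment} give $\E Y_t\le\E\,\cE_t+C\cR$. We conclude by Gr\"onwall's lemma.
\end{proof}

It remains to remove the assumptions of finite entropy and bounded vorticity.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
From now on constants may depend on all the data in the statement. We may assume $T\ge1$. Let $d_0=d_*(\bx)$. The balls $B(x_i,d_0/2)$ are disjoint, so $\log N\lesssim\log(2/d_0)$. The left side of \eqref{eq:main} is bounded uniformly in $N$, and $\cE_N(\bx,\theta_0)\ge-C\log(2/d_0)$. Up to enlarging $C_2$, it therefore suffices to consider large $N$.

\textit{Step 1: Truncation.} Choose $\kappa'<\kappa_\star$ and $q\in(1,p)$ such that $\kappa'(p/q-1)\ge\kappa(p+1)$, and set $M=N^{\kappa'/(p+1)}$. For large $N$ we have $\max\{1,\bar\gamma\}\le M\le N^{1/4}$. Moreover
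\begin{equation}\label{eq:choiceM}
 M^{1-p/q}\le N^{-\kappa},\qquad M^2N^{-\kappa'}\le N^{-\kappa}.
\end{equation}
Let $\theta_0^M$ be the truncation of $\theta_0$ at level $M$, and let $\theta^M$ be the corresponding solution. Fix $\lambda$ such that $\theta_0$ is $\lambda$-tame. By \eqref{eq:tails}, $\theta^M$ satisfies \eqref{eq:standing} with this $\lambda$.

The difference $\varphi=\theta_0-\theta_0^M$ satisfies $\|G*\varphi\|_{L^\infty}\lesssim\|\varphi\|_{L^q}\lesssim M^{1-p/q}$. Expanding \eqref{eq:modulated} and using \eqref{eq:stability}, we obtain
\begin{equation}\label{eq:truncation}
 |\cE_N(\bx,\theta_0^M)-\cE_N(\bx,\theta_0)|+\sup_{t\le T}\E\|\theta^M_t-\theta_t\|^2_{\dot H^{-1}}\lesssim N^{-\kappa}.
\end{equation}
In the rest of the proof, $\xi$, $\cE$ and $Y$ refer to the pair $(X,\theta^M)$. We put $h=C_3\log(2/d_0)$, with $C_3\ge1$ fixed in Step 3, and $\cR=hM^2N^{-\kappa'}$.

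\textit{Step 2: The initial layer.} Define
\[
 t_0=d_0^2N^{-3},\qquad\tau=\inf\{t:\max_i|X^i_t-x_i|\ge d_0/4\},\qquad\Omega_0=\{\tau>t_0\}\in\cF_{t_0}.
\]
Up to time $\tau$ we have $d_*\ge d_0/2$ and $|b_i|\lesssim M/d_0$. For large $N$, the drift moves each vortex by less than $d_0/8$ during $[0,t_0\wedge\tau]$. Doob's inequality and a union bound give
\begin{equation}\label{eq:badevent}
 \P(\Omega_0^c)\lesssim Nt_0d_0^{-2}=N^{-2}.
\end{equation}
Let $t\le t_0$. Lemma~\ref{lem:balance} and \eqref{eq:crude2} give
\[
 \E\,\cE_{t\wedge\tau}\le\cE_0+CM^3N^{-3},\qquad|\cE_{t\wedge\tau}|\lesssim hM^2 .
\]
Let $\E'$ be the expectation under $\P'=\P(\,\cdot\mid\Omega_0)$. From \eqref{eq:badevent} and then \eqref{eq:coercive2}, we deduce
\begin{equation}\label{eq:layer}
 \E'\cE_t\le\cE_0+C\cR,\qquad0\le\E'Y_t\le\cE_0+C\cR\qquad\text{for }t\le t_0 .
\end{equation}

\textit{Step 3: Later times.} For large $N$, $\P(\Omega_0)\ge1/2$. Under $\P'$, the variable $X_{t_0}$ thus has a density $F'\le2F_{t_0}$. By Proposition~\ref{prop:dynamics}~ii),
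\[
 \cH(F')\le2\cH(F_{t_0})+C\lesssim N\log(2+N^4d_0^{-2})\lesssim N\log(2/d_0).
\]
We choose $C_3$ so that $\cH(F')\le Nh$. Since $\Omega_0\in\cF_{t_0}$, the increments of the $B^m$ after $t_0$ are still independent Brownian motions under $\P'$. Hence Proposition~\ref{prop:main} applies to $(X_{t_0+\cdot},\theta^M_{t_0+\cdot})$ under $\P'$. Combined with \eqref{eq:layer}, it gives
\[
 \sup_{t\le T}\E'Y_t\le e^{CT}(\cE_0+C\cR).
\]
On $\Omega_0^c$ we simply use $\|\xi\|^2_{\dot H^{-s}}\lesssim M^2$. By \eqref{eq:coercive1} and \eqref{eq:badevent},
\[
 \sup_{t\le T}\E\|\mu^N_t-\theta^M_t\|^2_{\dot H^{-s}}\le C\,\cE_N(\bx,\theta^M_0)+C'\cR .
\]
Now \eqref{eq:main} follows from \eqref{eq:choiceM} and \eqref{eq:truncation}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
The measures $\gamma_i\delta_{X^i_0}$ are independent with mean $\theta_0$. Therefore
\[
 \E\,\cE_N(X_0,\theta_0)=-N^{-1}\langle G*\theta_0,\theta_0\rangle\le0,\qquad\E|\hat\mu^N_0(0)-\hat\theta_0(0)|^2\lesssim N^{-1}.
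\]
For $0<q<2(1-1/p)$, H\"older's inequality gives $\E|X^1_0-X^2_0|^{-q}<\infty$. Thus $\E\,d_*(X_0)^{-q}\lesssim N^2$, and $\E\log(2/d_*(X_0))\lesssim\log N$ by Jensen's inequality. We apply Theorem~\ref{thm:main} conditionally on $X_0$, with a slightly larger $\kappa$, and take expectations.
\end{proof}

\appendix
\section{Technical lemmas}\label{app}

We shall use the following elementary fact. If $g$ is smooth away from the origin and $|\nabla^lg(x)|\le|x|^{-q-l}$ for $0\le l\le4$ and some $q\in[0,2)$, then
\begin{equation}\label{eq:decay}
 |\hat g(k)|\lesssim_q|k|^{q-2}\qquad\text{for }k\ne0 .
\end{equation}
Indeed, cut $g$ smoothly at $|x|\sim1/|k|$, bound the inner part in $L^1$, and integrate by parts four times in the outer part.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
For non-integer $\beta>0$, let $\psi_\beta=\sum_{k\ne0}|k|^{-2\beta}e^{2\pi ik\cdot x}$. If $p_t$ denotes the periodic heat kernel, then
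\[
 \psi_\beta=\frac{(4\pi^2)^\beta}{\Gamma(\beta)}\int_0^\infty t^{\beta-1}(p_t-1)\dd t .
\]
Moreover, $\int_0^1t^{\beta-2}e^{-|x|^2/4t}\dd t$ equals $\Gamma(1-\beta)(|x|^2/4)^{\beta-1}$ plus an entire function of $|x|^2$. It follows that $\psi_\beta$ is smooth away from the origin, and that
\[
 \psi_\beta(x)-\pi^{2\beta-1}\frac{\Gamma(1-\beta)}{\Gamma(\beta)}|x|^{2\beta-2}
\]
is smooth near the origin. The coefficient is positive for $\beta=\alpha$ and for $\beta=2+\alpha$.

Now $U$ is a positive multiple of $\psi_\alpha$, and $\sC=-(2\pi)^{-2}\nabla^\perp\otimes\nabla^\perp\psi_{2+\alpha}$. With $P_x=\Id-P_x^\perp$, near the origin we thus have
\[
 Q(x)=c|x|^{2\alpha}\big[P_x+(1+2\alpha)P_x^\perp\big]+\tilde Q(x),\qquad D^2G(x)=\frac{P_x-P_x^\perp}{2\pi|x|^2}+\text{smooth},
\]
where $c>0$ and $\tilde Q$ is smooth, even and vanishes at the origin. This gives the bounds on $Q$. The trace of the product of the leading terms is $-\frac{c\alpha}\pi|x|^{2\alpha-2}$, and we choose $c_1$ so that $-c_1U$ has the same singularity. Since $\tilde Q$ vanishes to second order, the remaining terms satisfy $|\nabla^lR|\lesssim_l|x|^{-l}$. The decay of $\hat R$ follows from \eqref{eq:decay}.

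Finally, $\Tr[QD^2G]=\dive(Q\nabla G)$ away from the origin, and $|Q\nabla G|\lesssim|x|^{2\alpha-1}$. So this function has zero mean, and hence so does $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euler}]
\textit{Step 1: Stability.} Let $\theta,\tilde\theta$ be two solutions in $L^2_{\omega,t}\dot H^{-\alpha}$, and assume that $\theta_t$ is $\lambda$-tame for all $t$. Set $\xi=\tilde\theta-\theta$, $w=K*\xi=\tilde u-u$ and $w^\delta=\chi_\delta*\chi_\delta*w$. By \eqref{eq:weak} and It\^o's formula,
\begin{equation}\label{eq:app-balance}
 \frac{\mathrm d}{\mathrm dt}\E\langle G^\delta*\xi,\xi\rangle=-2\,\E\langle w^\delta,(w\cdot\nabla)u+(\tilde u\cdot\nabla)w\rangle+\E\langle\Tr[QD^2G^\delta]*\xi,\xi\rangle .
\end{equation}
The kernels $\Tr[QD^2G^\delta]$ have zero mean and converge in $L^1$ to $-c_1U+R$. By \eqref{eq:decay}, their Fourier coefficients are $O(|k|^{-2\alpha})$ uniformly in $\delta$.

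The fields $w$ and $\tilde u$ belong to $L^2_{\omega,t}L^{2/\alpha}\cap L^\infty_{\omega,t}W^{1,p_\star}$, and $\frac\alpha2+\frac\alpha2+\frac1{p_\star}=1$. We can therefore let $\delta\to0$ in the time-integrated form of \eqref{eq:app-balance}. The same integrability shows, by mollification, that $\langle w,(\tilde u\cdot\nabla)w\rangle=0$. If $\eps_0$ is small enough, \eqref{eq:tril-critical}, \eqref{eq:GU} and Lemma~\ref{lem:kernel} give
\[
 \E\|w_t\|_{L^2}^2+c\,\E\int_0^t\|\xi\|^2_{\dot H^{-\alpha}}\dd t'\le\|w_0\|^2_{L^2}+C\int_0^t\E\|w\|_{L^2}^2\dd t' .
\]
Gr\"onwall's lemma proves \eqref{eq:stability} for this pair.

\textit{Step 2: Bounded data.} Let $|\theta_0|\le M$, and add a viscosity $\nu\Delta\theta$ to the equation, with $\nu>0$. The resulting equation is coercive. By the standard variational theory (see \cite{AV}, or \cite[Sec.~3]{LT}), it has a unique solution $\theta^\nu$ with paths in $C_tL^2\cap L^2_tH^1$, adapted to $W$.

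Let $\Psi\in C^2(\R)$ be convex with bounded second derivative. The fields $u^\nu$ and $\sigma_m$ are divergence free, and the It\^o term cancels the contribution of $\frac{c_0}2\Delta$. So It\^o's formula \cite{Kry} gives
\[
 \dd\int\Psi(\theta^\nu)=-\nu\int\Psi''(\theta^\nu)|\nabla\theta^\nu|^2\dd t\le0 .
\]
By approximation, $\theta^\nu$ satisfies \eqref{eq:tails}; in particular $|\theta^\nu|\le M$.

When Step 1 is applied to $\theta^\nu$ and $\theta^{\tilde\nu}$, the viscous terms add at most $C(\nu+\tilde\nu)M^2$ to \eqref{eq:app-balance}. Hence $\theta^\nu$ is Cauchy in $L^2_{\omega,t}\dot H^{-\alpha}$ as $\nu\to0$, and its mean is constant. The velocities converge in $L^2_{\omega,t}L^2$, and for every $\xi$
\[
 \sum_m\langle\xi,\sigma_m\cdot\nabla\varphi\rangle^2\lesssim_\varphi\|\xi\|^2_{H^{-1}} .
\]
So every term in the integrated form of \eqref{eq:weak} converges in $L^1_\omega C_t$. Along a subsequence, almost surely, each Fourier coefficient of $\theta^\nu$ converges uniformly in time. The limit is a solution adapted to $W$, and it satisfies \eqref{eq:tails} by weak lower semicontinuity.

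\textit{Step 3: General data.} The truncations $\theta_0^M$ of $\theta_0\in L^{p_\star}$ converge in $L^{p_\star}\subset H^{-1}$, and they are all $\lambda$-tame for one $\lambda$. By Step 1, the corresponding solutions are Cauchy in $L^2_{\omega,t}H^{-\alpha}$. We pass to the limit as in Step 2 and obtain a solution satisfying \eqref{eq:tails}. Step 1, applied to this solution and any other, gives uniqueness and \eqref{eq:stability}.
\end{proof}

\end{document}
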